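\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eK}{\mathsf{K}}
\newcommand{\eE}{\mathsf{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Delsarte's bound for real and complex spheres is exponentially
loose at every acute angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schoenberg's theorem leads to the linear programming bound for the number
of unit vectors in $\R^n$ with pairwise scalar products at most $s$. The
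exponential rate of this bound as $n\to\infty$ was recently found by
Salmon. We prove that for every $0<s<1$ the rate of actual configurations
is strictly smaller. In particular, kissing numbers are exponentially
smaller than their linear programming bound. We show that the scalar
products in an extremal configuration would have to oscillate at many
different frequencies, and that two close frequencies are incompatible.
The size of the gain is not estimated.

The corresponding statement is proved for complex spheres and disc
polynomials.
\end{abstract}

\section{Introduction and main results}

Schoenberg \cite{S} determined the class $\mathcal P(\Sp^{n-1})$ of
continuous functions $f:[-1,1]\to\R$ for which $f(\xi\cdot\eta)$ is a
positive definite kernel on the unit sphere of $\R^n$. For $n\ge3$ put
$\la=n/2-1$, and let $G_k=C_k^{(\la)}/C_k^{(\la)}(1)$ be the normalized
Gegenbauer polynomials. They are orthogonal for the probability density
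$w(t)$ proportional to $(1-t^2)^{\la-1/2}$. The class consists of the sums
$$
f=\sum_{k=0}^\infty f_kG_k,\qquad f_k\ge0,\quad\sum_kf_k<\infty .
$$
Berg, Peron and Porcu \cite{BPP} describe what happens to this expansion,
and to its complex analogue, when $f$ is fixed and $n\to\infty$. In the main
geometric application of Schoenberg's theorem, $f$ varies with $n$.

Let $0<s<1$. An {\it $s$-code} is a subset of $\Sp^{n-1}$ in which distinct
points have scalar product at most $s$. We write $N(n,s)$ for the largest
size of an $s$-code, so $N(n,1/2)$ is the kissing number. Call
$f\in\mathcal P(\Sp^{n-1})$ {\it admissible} if $f_0=1$ and $f\le0$ on
$[-1,s]$. Summing $f$ over all pairs from a code gives the linear
programming bound, or Delsarte bound, of \cite{DGS,KL}:
$$
N(n,s)\le D(n,s):=\inf\{f(1)\mid f\text{ admissible}\}.
$$

Kabatiansky and Levenshtein \cite{KL} used it in 1978 to prove, for example,
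that $N(n,1/2)\le2^{(0.401+o(1))n}$. Their exponents were improved in 2026 by
OpenAI \cite[Chapter 2]{O}, still within this method. Salmon then found the
exact limit of the method. We state his result in our own normalization, with
natural logarithms. Let $\eK,\eE$ be the complete elliptic integrals of
modulus $\kappa\in(0,1)$, let $\eK'=\eK(\sqrt{1-\kappa^2})$, and define
\begin{equation}\label{eq:R}
s=\frac{\eK-\eE}{\kappa\eK},\qquad
R(s)=\frac12\log\frac{\sqrt\kappa\,\eK}{\pi}
+\frac{\eK'\bigl(2\eE-(1-\kappa^2)\eK\bigr)}{2\pi}.
\end{equation}
Here $s$ increases from $0$ to $1$ with $\kappa$, and $R(0+)=0$. By
differentiation and Legendre's relation, $dR/ds=\kappa\eK\eK'/\pi$.

\begin{thm}\label{thm:Salmon}{\rm (Salmon \cite{Sa})} For $0<s<1$,
$$
\lim_{n\to\infty}\frac1n\log D(n,s)=R(s).
$$
\end{thm}

This is the best upper exponent for $N(n,s)$ that we know of in the
literature. For the kissing number it is $R(1/2)/\log2\approx0.3966$ in base
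two. No admissible function can improve it. Our main result is that it is
nevertheless never the true exponent.

\begin{thm}\label{thm:main1} For every $0<s<1$,
$$
\limsup_{n\to\infty}\frac1n\log N(n,s)<R(s).
$$
Equivalently, there is $c(s)>0$ such that $N(n,s)\le e^{-c(s)n}D(n,s)$ for
all large $n$. In particular this holds for the kissing number.
\end{thm}

The proof occupies Section 2. Suppose that codes of rate $R(s)$ exist. We
first show that the distribution of their scalar products oscillates, with
subexponential loss of amplitude, at frequencies which fill an interval. This
persists when the pairs are given complex weights
(Proposition~\ref{thm:osc}). The starting point is an obstacle problem for
subharmonic functions with an elliptic solution, the approach by which the
lower estimate in Theorem~\ref{thm:Salmon} is obtained in \cite{Sa}.

One frequency alone is no contradiction, since it occurs for the shells of an
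integral lattice. We use one frequency to build a weight, find a slightly
different frequency for that weight, and show that the resulting sum over
quadruples must cancel (Proposition~\ref{thm:two}). This last step combines
the double large sieve of Bombieri and Iwaniec \cite{BI} with the familiar use
of H\"older's inequality to pass to iterated sums, as in Bourgain \cite{B}.

\bigskip

We turn to the unit sphere $\Omega_{2q}$ of $\C^q$. Let
$\mathcal P(\Omega_{2q})$ be the class of continuous functions $f$ on the
closed unit disc for which $f(\xi\cdot\eta)$ is positive definite on
$\Omega_{2q}$, the scalar product now being hermitian. By Menegatto and Peron
\cite{MP}, these are the series $\sum f_{j,k}R^{q-2}_{j,k}$ in disc
polynomials with summable coefficients $f_{j,k}\ge0$.

Let $N_\C(q,s)$ be the largest number of points of $\Omega_{2q}$ with
$|\xi\cdot\eta|\le s$ for $\xi\ne\eta$. Let $D_\C(q,s)$ be the infimum of
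$f(1)$ over real-valued $f\in\mathcal P(\Omega_{2q})$ with $f_{0,0}=1$ and
$f(\zeta)\le0$ for $|\zeta|\le s$. As before, $N_\C(q,s)\le D_\C(q,s)$.

\begin{thm}\label{thm:main2} For every $0<s<1$,
$$
\limsup_{q\to\infty}\frac1q\log N_\C(q,s)
<\lim_{q\to\infty}\frac1q\log D_\C(q,s)=2R(s).
$$
\end{thm}

This is deduced in Section 3.

\section{Proofs in the case of real spheres}

We fix $s$ and write $R=R(s)$. Since $N(n,s)\le N(n+1,s)$, we may let
$n\to\infty$ through even values, so that $\la$ is an integer. Dependence on
$n$ is usually suppressed. A quantity is {\it negligible} if it is
$O(e^{-cn})$ for some $c>0$. The letters $c,C$ denote positive constants
independent of $n$. We write $z=x+iy$, and $\pm J=J\cup(-J)$ for an interval
$J$.

For a continuous function $f$ on $[-1,1]$ put
$\widetilde f(z)=\int_{-1}^1e^{\la zt}f(t)w(t)\,dt$. In terms of modified
Bessel functions,
\begin{equation}\label{eq:Gk}
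\widetilde G_k(z)=\la!\Bigl(\frac2{\la z}\Bigr)^{\la}I_{\la+k}(\la z),\qquad
|I_{\la+k}(iy)|\le1,\qquad|\widetilde G_0(z)|\le e^{\la|z|^2/4}.
\end{equation}
For $v\ge1$, $x\ge0$ and $z\ne0$ let
$$
\psi_v(z)=\Re\Bigl(\sqrt{v^2+z^2}+v\log\frac z{v+\sqrt{v^2+z^2}}\Bigr),\qquad
\phi_v(z)=\psi_v(z)-\log\frac{e|z|}2 .
$$
Then $\psi_v(iy)\le0$. If $v=1+k/\la$ stays bounded, the uniform expansions
for large order \cite[Sections 10.20, 10.41]{DLMF} give
\begin{equation}\label{eq:Debye}
\widetilde G_k(x)=e^{\la\phi_v(x)+o(n)},\qquad
|K_{\la+k}(\la z)|\le e^{-\la\psi_v(z)+o(n)}.
\end{equation}
These hold locally uniformly on $x>0$ and on $\{x\ge0,\ z\ne0\}$ respectively.

We begin with the solution of the obstacle problem. Put $b=2\eK/\pi$,
$a=\kappa b$ and $\gamma(Y)=(Y(Y-a^2))^{-1/2}$. For $x>0$ define
$$
T(z)=\frac{\sqrt{z^2+a^2}\sqrt{z^2+b^2}}\pi
\int_{b^2}^\infty\frac{\gamma(Y)\,dY}{\sqrt{Y-b^2}\,(Y+z^2)},\qquad
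u(z)=\Re\int_0^zT .
$$
The function $T$ extends continuously to the closed half-plane, including
$\infty$. We extend $u$ to $\C$ as an even function of $x$. It is Lipschitz
and even in $y$. Let $\Sigma=\{iy\mid |y|\le a\text{ or }|y|\ge b\}$.

\begin{lemma}\label{thm:u}
\begin{enumerate}
\item[{\rm(i)}] The right derivative $u_x(iy)=\Re T(iy)$ vanishes for
$a\le|y|\le b$ and is positive otherwise. Thus $u$ is subharmonic, and
harmonic off $\Sigma$.
\item[{\rm(ii)}] $u(iy)=0$ for $|y|\le a$. The function $u(iy)+\log(ey/2)$ is
non-decreasing for $y>0$ and equals $2R$ for $y\ge b$.
\item[{\rm(iii)}] $T$ extends to an even holomorphic function near $0$, with
$T(0)=s$. Likewise $T(z)+1/z$ extends evenly near $\infty$, with value $1$
there.
\item[{\rm(iv)}] For each $X$ there is $c>0$ such that
$u(z)\le u(x)-c\,x\min(y^2,1)$ for $0\le x\le X$. Moreover $u$ is convex on
$\R$.
\item[{\rm(v)}] $u(x)>\phi_1(x)$ for $x>0$.
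\end{enumerate}
\end{lemma}

\begin{proof} The substitution $Y=b^2/\sin^2\vartheta$ gives $T(0)=s$ and
$T(\infty)=1$. Clearly $T(iy)>0$ for $0\le y<a$, and $T(iy)/i>0$ for $a<y<b$.
With $1$ in place of $\gamma$ the integral would be $\pi/\sqrt{z^2+b^2}$.
Hence for $y>a$
$$
T(iy)=\frac iy+\frac{i\sqrt{y^2-a^2}\sqrt{b^2-y^2}}\pi\int_{b^2}^\infty
\frac{\gamma(Y)-\gamma(y^2)}{Y-y^2}\,\frac{dY}{\sqrt{Y-b^2}},
$$
where $\sqrt{b^2-y^2}=i\sqrt{y^2-b^2}$ for $y>b$. The last integral is
negative. So $T(iy)/i<1/y$ for $a<y<b$, and $T(iy)-i/y>0$ for $y>b$. Since
$u_y=-\Im T$, this and Schwarz reflection prove (i)--(iii), with some constant
$\ell$ in place of $2R$.

The singularities of $T$ at $\pm ia,\pm ib$ are of square root type. Therefore
$\partial u/\partial\kappa$ is continuous. It is bounded by (iii), harmonic
off $\Sigma$, zero on the middle slit and equal to $d\ell/d\kappa$ on the
outer slits. It follows that
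$$
\frac{\partial u}{\partial\kappa}=\frac{d\ell}{d\kappa}\,\frac b{\eK'}\,
\Re\int_0^z\frac{d\zeta}{\sqrt{\zeta^2+a^2}\sqrt{\zeta^2+b^2}},\qquad x>0 .
$$
Differentiating at $z=0$ we find $d\ell/ds=a\eK'=2\,dR/ds$. For $\kappa=0$ we
have $T=(\sqrt{1+z^2}-1)/z$, $u=\phi_1$ and $\ell=0$. Thus $\ell=2R$, and (v)
follows from $\partial u/\partial\kappa>0$.

In the first quadrant $\Im T$ is bounded and harmonic, with non-negative
boundary values which are not all zero. The Poisson formula in the variable
$z^2$ gives $\Im T\ge c\,xy$ on bounded sets. This proves the inequality in
(iv), and $u_{xx}=-u_{yy}\ge0$ on the positive axis.
\end{proof}

Two transforms of $u$ will be needed:
$$
u^*(t)=\sup_{x\ge0}\bigl(|t|x-u(x)\bigr),\qquad
B(v)=\inf_{x>0}\bigl(u(x)-\phi_v(x)\bigr).
$$
The function $u^*$ is continuous on $(-1,1)$ and zero on $[-s,s]$. By the
lemma, $u-\phi_v\to2R$ at infinity, and for large $v$ the convergence along the
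positive axis is from above. For $v>1$ we have $u-\phi_v\to+\infty$ at $0$.
Also $\phi_v(x)$ decreases to $-\infty$ as $v\to\infty$. Hence $B$ is
continuous and non-decreasing on $[1,\infty)$, and $B(v)=2R$ for large $v$. By
(v), $B(1)=0$ and the minimizers tend to $0$ as $v\downarrow1$.

By Theorem~\ref{thm:Salmon} we can fix admissible functions $f$ with
$f(1)\le e^{nR+o(n)}$. The next result shows that they cannot be small.

\begin{prop}\label{thm:opt} Locally uniformly for $t\in(-1,s]$, and uniformly
for $k\ge0$,
$$
\int_{-1}^t|f|w\ge e^{-\la u^*(t)-o(n)},\qquad
\sum_{j\le k}f_j\ge e^{\la B(1+k/\la)-o(n)} .
$$
\end{prop}

\begin{proof} Let $L=\int|f|w\ge1$. Then $|\widetilde f(z)|\le Le^{\la|x|}$,
and \eqref{eq:Gk} gives
$|\widetilde f(iy)|\le f(1)e^{o(n)}(2/(e|y|))^\la$. So the estimate
\begin{equation}\label{eq:PL}
|\widetilde f(z)|\le Le^{\la u(z)+o(n)}
\end{equation}
holds uniformly on $\Sigma$. The function
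$V=\la^{-1}\log|\widetilde f/L|-u$ is subharmonic off $\Sigma$ and grows at
most logarithmically. By the Phragm\'en--Lindel\"of principle, \eqref{eq:PL}
holds on $\C$. Fourier inversion and Lemma~\ref{thm:u}(iv) now give, for each
real $x$,
\begin{equation}\label{eq:inv}
|f(t)|w(t)\le Le^{\la(u(x)-xt)+o(n)} .
\end{equation}

We claim that $\max_\Delta V\to0$ for each closed disc $\Delta$ disjoint from
$\Sigma$. Otherwise $V\le o(1)-c\varpi$ along a subsequence, where $\varpi$ is
the harmonic measure of $\partial\Delta$ in the connected set
$\C\setminus(\Sigma\cup\Delta)$. By Hopf's lemma $\varpi(z)\ge cx$ for
$|y|\le a/2$ and small $x>0$. For $|y|\ge a/2$ we have $u(z)\le u(x)-cx$. So in
\eqref{eq:inv} we may replace $u(x)=sx+O(x^3)$ by $u(x)-cx$ for small $x>0$.
This makes $L^{-1}\int_s^1|f|w$ negligible. But admissibility implies that it
is at least $1/2$, and the claim follows.

The rest is the argument of the G\"artner--Ellis theorem. Fix $x>0$. By the
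claim, $\int|f|we^{-\la xt}dt\ge Le^{\la u(x)-o(n)}$. Apply \eqref{eq:inv} at
points close to $-x$, on either side. It shows that the set
$|t+u'(x)|>\delta$ contributes a negligible fraction of this integral, for
every $\delta>0$. Thus any neighbourhood of $-u'(x)$ has $|f|w$-mass at least
$e^{-\la u^*(u'(x))-o(n)}$. Since $u'$ takes all values in $(s,1)$, the first
assertion follows by monotonicity and the continuity of $u^*$.

The Taylor coefficients of $\widetilde f$ are non-negative. So the claim and
\eqref{eq:PL} give
$$
\sum_kf_k\widetilde G_k(x)=Le^{\la u(x)+o(n)},\qquad x>0 .
$$
Since $\widetilde G_k(x)$ decreases with $k$, only bounded $v=1+k/\la$ matter
here. Comparison with the same sum at nearby points shows, by
\eqref{eq:Debye}, that the terms with $|\phi_v'(x)-u'(x)|>\delta$ contribute a
negligible fraction. Now $\phi_v'(x)=(\sqrt{v^2+x^2}-1)/x$. The sum is
therefore concentrated at $v=v(x)\ge1$, where
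$v(x)^2=(1+xT(x))^2-x^2$. For every $v>v(x)$ we get
$$
\liminf\la^{-1}\log\sum_{j\le\la(v-1)}f_j\ge u(x)-\phi_{v(x)}(x)\ge B(v(x)).
$$
The function $v(x)$ is continuous, tends to $1$ at $0$, and has a finite limit
at $\infty$, where the middle expression tends to $2R$. Together with $f_0=1$
this proves the second assertion for each fixed $v\ge1$. It is uniform because
both sides are monotone and $B$ is continuous and eventually constant.
\end{proof}

Call a sequence of $s$-codes $\cC\subset\Sp^{n-1}$, for infinitely many even
$n$, {\it extremal} if $|\cC|=e^{nR+o(n)}$. A {\it weight} is a convex
combination $W$ of kernels $\alpha(\xi)\beta(\eta)$ on $\cC$, where
$\alpha,\beta$ are complex functions bounded by $1$. Put
$$
A_W=\frac1{|\cC|^2}\sum_{\xi,\eta\in\cC}W(\xi,\eta)\,\delta_{\xi\cdot\eta},
\qquad\widehat A_W(k)=\int G_k\,dA_W,\qquad A=A_1 .
$$
Then $|A_W|\le A$, and $A$ is carried by $[-1,s]\cup\{1\}$. Fix $\delta_0>0$
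so small that $2(1-\delta_0)^2-1>s$. For each $\xi$ at most one $\eta\in\cC$
has $\xi\cdot\eta<-1+\delta_0$. So the mass of $A$ outside $[-1+\delta_0,s]$ is
at most $2/|\cC|$. We also need the Mehler kernel
$$
M_r(t)=(1-r^2)^{-n/2}\exp\frac{nr(t-r)}{1-r^2},\qquad|r|<1 .
$$

\begin{prop}\label{thm:apriori} Let $\cC$ be extremal. There is
$r_0\in(0,1/2)$ such that, uniformly in the weight $W$, in $k\ge1$ and in
$|r|\le r_0$,
\begin{gather}
\int_{[-1+\delta_0,s]}e^{-\la u^*}\,\frac{dA}w\le e^{o(n)},\label{eq:A1}\\
|\widehat A_W(k)|\le k^2e^{-\la B(1+k/\la)+o(n)},\label{eq:A2}\\
\int M_r\,dA\le e^{o(n)}.\label{eq:A3}
\end{gather}
\end{prop}

\begin{proof} Since $\int f\,dA\ge0$, we have
$\int|f|\,dA\le2f(1)/|\cC|\le e^{o(n)}$. Recall that for $k\ge1$
$$
tG_k=\frac{kG_{k-1}+(k+2\la)G_{k+1}}{2(k+\la)},\qquad
-\frac1{w(t)}\int_{-1}^tG_kw=\frac{G_{k-1}-G_{k+1}}{2(k+\la)} .
$$
The function $\varphi(t)=w(t)^{-1}\int_{-1}^t(1-f)w$ vanishes at $1$, and its
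Gegenbauer coefficients are at most those of $tf$. Since $\widehat A\ge0$, we
get $\int\varphi\,dA\le\int tf\,dA\le e^{o(n)}$. On $[-1,s]$ we have
$\varphi w\ge\int_{-1}^t|f|w$, so Proposition~\ref{thm:opt} gives
\eqref{eq:A1}.

By the Cauchy--Schwarz inequality it suffices to prove \eqref{eq:A2} for
$W=\alpha(\xi)\overline{\alpha(\eta)}$, when $\widehat A_W\ge0$. The recurrence
for $tG_j$ defines a nearest neighbour Markov chain on the indices, with upward
drift $\la/(j+\la)$. Started at any $j\le k$, it reaches $k$ in expected time
at most $k(k+\la)/\la\le2k^2$. So it does so within $4k^2$ steps with
probability at least $1/2$. Therefore
$$
\frac12\widehat A_W(k)\sum_{j\le k}f_j
\le\sum_{m=0}^{4k^2}\int t^mf\,dA_W\le k^2e^{o(n)},
$$
and Proposition~\ref{thm:opt} gives \eqref{eq:A2}.

By concavity of $\log(1-t^2)$ we have $M_r(t)\le(1-t^2)^{-n/2}$. Choose $r_0$
so small that $M_r(1)\le|\cC|$ for $0\le r\le r_0$ and large $n$. For such $r$
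we have $M_r\le1$ on $[-1,0]$, so \eqref{eq:A3} follows from \eqref{eq:A1}.
Finally $\int M_{-r}\,dA\le\int M_r\,dA$, because $A$ has non-negative moments.
\end{proof}

The main analytic step is the construction of a test function. It is
exponentially smaller than \eqref{eq:A1} and \eqref{eq:A2} require, except in
one prescribed band of frequencies.

\begin{prop}\label{thm:test} Let $0<t_0<s$. Let $J$ be an open interval with
$\overline J\subset(0,a)$ and $T(iy)<t_0/8$ on $\overline J$. For every
$\eps_0>0$ there are continuous complex functions $g=\sum g_kG_k$ such that
$|\widetilde g(iy)|\le e^{\eps_0n+o(n)}$ on $\pm J$ and, with
$$
g_J(t)=\frac\la{2\pi}\int_{\pm J}\widetilde g(iy)e^{-i\la yt}\,dy,
$$
the following quantities are negligible:
\begin{enumerate}
\item[{\rm(a)}] $|g_0-1|+\sum_{k\ge1}k^2|g_k|e^{-\la B(1+k/\la)}$;
\item[{\rm(b)}] $\sup_{|t|\le s}|gw-g_J|$ and $\sup_{t_0/2\le|t|\le s}|g_J|$;
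\item[{\rm(c)}] $\sup_{-1+\delta_0\le t\le-s}|g|we^{\la u^*}$.
\end{enumerate}
\end{prop}

\begin{proof} The small parameters $x_1,\eps,\vr_0,\delta$ below are chosen in
this order and do not depend on $n$.

\medskip\noindent{\it Step 1: a harmonic perturbation.} We need a bounded
harmonic function $h$ on $x>0$, even in $y$ and smooth up to the boundary with
bounded gradient, such that
\begin{itemize}
\item $h(iy)=-y^4$ near $0$, $h(iy)<0$ for $0\ne y\notin\pm J$, and $h(iy)=-1$
for $y\ge\sup J$;
\item $h_x(0)=0$, and $h(x)<0$ for $0<x\le\infty$;
\item $h_x(iy)>0$ for $a\le y\le b$.
\end{itemize}
Let $h_0$ be the Poisson integral of smooth even boundary values with the first
property. Let $\eta_1,\eta_2,\eta_3$ be independent random variables with
smooth densities supported in disjoint compact subintervals of $J$. Put
$$
h_1=\E\Re\frac z{z^2+\eta_1^2},\qquad
h_2=-\E\Re\frac{z^3(z^2+4b^2)}{\prod_{j=1}^3(z^2+\eta_j^2)} .
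$$
These are Poisson integrals of smooth functions supported in $\pm J$. Choose
the real number $m_1$ so that $(h_0+m_1h_1)_x(0)=0$. On the positive axis
$h_0+m_1h_1$ is then $O(x^3)$ at $0$, by reflection, and tends to $-1$ at
$\infty$. There $h_2$ is negative, and $h_2\sim-cx^3$ at $0$. Also
$$
(h_2)_x(iy)=-\frac d{dy}\,\E\frac{y^3(4b^2-y^2)}{\prod_j(y^2-\eta_j^2)}>0,
\qquad a\le y\le b .
$$
So $h=h_0+m_1h_1+m_2h_2$ works for large $m_2$.

Let $u_1=u+\eps h$, extended evenly in $x$, and put
$\omega=u_1+\log(e|z|/2)$. For small $\eps$, Lemma~\ref{thm:u} shows that the
right derivative $(u_1)_x(iy)$ is positive for all $y$. Hence $u_1$ is
subharmonic. Moreover $\omega(iy)$ is non-decreasing for $y>0$ and equals
$2R-\eps$ for $y\ge b$. Since $h(z)-h(x)-h(iy)=O(x\min(y^2,1))$, we also have
\begin{equation}\label{eq:ridge}
u_1(z)\le u(x)+\eps h(x)+\eps h(iy)-c\,x\min(y^2,1),\qquad0\le x\le X+1 .
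\end{equation}
Here $X$ is defined by $u'(X)=1-\delta_0$, and $c$ is independent of $\eps$.

\medskip\noindent{\it Step 2: a modification near the origin.} Near $0$, the
restriction of $u_1$ to $x>0$ continues harmonically as
$p=sx+\sum_{j\ge3}p_j\Re z^j$ with real $p_j$. We use
$1-\cos j\vartheta\le j^2(1-\cos\vartheta)$. For small $\vr_0$, and for
$|z|\le2\vr_0$ and $1\le v\le2$, this gives
\begin{equation}\label{eq:p}
p(z)\le u(|z|)-\tfrac s2(|z|-x),\qquad
\phi_v(z)\ge\phi_v(|z|)-\tfrac s4(|z|-x),
\end{equation}
the second inequality for $x\ge0$. On that disc $u_1(z)=\max(p(z),p(-z))$. Put
$$
U(z)=u(|z|)-\tfrac s4(|z|-|x|)\ge\tfrac34s|z|,\qquad P(z)=\E\log|z-i\eta_1| .
$$

We construct a Lipschitz subharmonic function $u_2$ on $\C$ with
$|u_2-u_1|\le\delta$, such that $u_2-cP$ is still subharmonic for some $c>0$.
For $|z|\le\vr_0$ it will satisfy
\begin{align}
u_2&\le U-c,\label{eq:a}\\
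u_2&\ge|z|^2/4&&\text{if }2\vr_2\le|z|\le3\vr_2,\label{eq:b}\\
u_2&\le u_1-c&&\text{if }x\le0,\ |z|\ge\Lambda\vr,\label{eq:c}\\
u_2&\le sx-\vr^{11/4}/2&&\text{if }x\le0,\ |z|=\Lambda\vr.\label{eq:d}
\end{align}
Here $\Lambda$ is an absolute constant, $\vr$ is as small as we please, and
$3\vr_2<\Lambda\vr$.

Let $\sigma(z)=\Re z^{5/2}$ for $|\arg z|\le\pi/5$, and $\sigma=0$ elsewhere.
For a small fixed $d>0$ put
$$
\sigma_1(z)=4d^{-5/2}\sum_\pm\sigma\bigl(e^{\pm i\pi/4}(z+\tfrac12)+d\bigr)-2 .
$$
This function is subharmonic and at least $2$ on the broken line
$\Gamma=\{x+\frac12=|y|\}$. It equals $-2$ near $0$, in the sector
$|\arg z|\le\pi/20$, and on $\{x\le0,\ |z|\ge\Lambda\}$ for some $\Lambda$.
Define $\beta_0=\max(\sigma_1,-1)$ to the left of $\Gamma$, and
$\beta_0=\max(\sigma_1,-\Re\frac z{1+z})$ to the right. Both expressions equal
$\sigma_1$ near $\Gamma$, so $\beta_0$ is subharmonic on $\C$. Now set
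$$
\beta(z)=\vr^{11/4}\beta_0(z/\vr),\qquad
q_1(z)=\max\bigl(p(z)+\beta(z),\ p(-z)-\sqrt\vr\bigr),\qquad|z|\le2\vr_0 .
$$
We have $|\beta(z)|\le C\vr^{1/4}|z|$, so $q_1\to u_1$ uniformly as $\vr\to0$.
In the sector, $\beta(z)\le-c|z|$ with $c$ depending on $\vr$. Outside the
sector, $\beta$ is absorbed by $\frac s8(|z|-x)$ when $\vr$ is small. So
\eqref{eq:p} gives
$$
q_1\le U-2c_1|z|\quad\text{for some }c_1\in(0,s/4).
$$
For small $\vr$, the function $q_1$ satisfies \eqref{eq:c} and \eqref{eq:d}
strictly, because $\beta=-\vr^{11/4}$ on those sets and $p=sx+O(|z|^3)$.

Next, $q_1$ is harmonic on a small disc $|z|\le\vr_1$, and $q_1(0)=0$. Let
$l(z)=|z|$ on this disc, and $l(z)=\vr_1(1+\log(|z|/\vr_1))$ outside. Then $l$
is subharmonic, $l\le|z|$, and $\Delta l=1/|z|$ on the disc. Let $\chi$ be a
smooth function of $\log|z|$ which increases from $0$ on $|z|\le3\vr_2$ to $1$
on $|z|\ge\vr_1$. If $\vr_2/\vr_1$ is small, $\chi$ can be taken to vary so
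slowly that $|\Delta(\chi q_1)|\le c_1/|z|$ on the disc. Then
$$
q_2=\chi q_1+c_1(l-\vr_2)
$$
is subharmonic. It satisfies \eqref{eq:a} with $c=c_1\vr_2$, and it satisfies
\eqref{eq:b} for small $\vr_2$. It tends uniformly to $q_1$ as $\vr_1\to0$, so
\eqref{eq:c} and \eqref{eq:d} are preserved.

Finally let $\delta'=\sup|q_2-u_1|$ and
$l_1=\log(2|z|/(3\vr_0))-P(z)+P(0)$. The function $l_1$ is bounded on
$|z|\ge\vr_0$. As $\vr_0$ is small, $l_1\le-1/4$ on $|z|=\vr_0$ and
$l_1\ge1/4$ on $|z|=2\vr_0$. Define $u_2$ as $q_2$ for $|z|\le\vr_0$, as
$u_1+5\delta'l_1$ for $|z|\ge2\vr_0$, and as the maximum of the two in between.
The Riesz measure of $u_1$ dominates a positive multiple of that of $P$. So
$u_2$ has all the required properties when $\delta'$ is small.

\medskip\noindent{\it Step 3: the function $g$.} Let $\chi_1$ be a smooth
cut-off, equal to $1$ on $|z|\le2\vr_2$ and to $0$ on $|z|\ge3\vr_2$.
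H\"ormander's theorem \cite[Theorem 4.4.2]{H} states that, for subharmonic
$\Phi$, the equation $\bar\partial Y=\Theta$ has a solution with
$\int|Y|^2e^{-\Phi}(1+|z|^2)^{-2}\le\int|\Theta|^2e^{-\Phi}$. Take
$\Theta=\widetilde G_0\bar\partial\chi_1$ and $\Phi=2\la u_2-24P$, which is
subharmonic for large $n$. By \eqref{eq:Gk} and \eqref{eq:b},
$|\Theta|\le Ce^{\la u_2}$. The Cauchy--Pompeiu formula on discs of radius
$1/\la$ then gives
$$
|Y(z)|\le C\la(1+|z|)^{-10}e^{\la u_2(z)} .
$$
The function $F=\chi_1\widetilde G_0-Y$ is entire and obeys the same bound for
$|z|\ge3\vr_2$. Using \eqref{eq:Gk} and \eqref{eq:a} we also obtain
\begin{equation}\label{eq:F}
\begin{aligned}
|F(z)|&\le(1+|z|)^{-10}e^{\la(u_1(z)+\delta)+o(n)}&&(z\in\C),\\
|F(z)-\widetilde G_0(z)|&\le e^{\la(U(z)-c_2)+o(n)}&&(|z|\le\vr_0),
\end{aligned}
\end{equation}
for some $c_2>0$.

Let $H(z)=(\la z/2)^\la F(z)/\la!$, so that
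$|H|\le(1+|z|)^{-10}e^{\la(\omega+\delta)+o(n)}$. We have
$\omega\le|x|+O(1)$. By the Paley--Wiener theorem,
$H(z)=\int e^{\la zt}\varphi(t)\,dt$ with $\varphi\in C^4(\R)$ supported in
$[-1,1]$ and of $C^4$-norm at most $e^{\la(2R-\eps+\delta)+o(n)}$. Insert
$e^{\zeta\cos\vartheta}=I_0(\zeta)+2\sum_{\nu\ge1}I_\nu(\zeta)\cos\nu\vartheta$.
Since $H$ vanishes to order $\la$ at $0$,
$$
H(z)=\sum_{k\ge0}g_kI_{\la+k}(\la z),\qquad
g_k=2\int_0^\pi\varphi(\cos\vartheta)\sin\vartheta\,
\cos((\la+k)\vartheta)\,d\vartheta .
$$
Four integrations by parts give
\begin{equation}\label{eq:flat}
|g_k|\le k^{-4}e^{\la(2R-\eps+\delta)+o(n)},\qquad k\ge1 .
\end{equation}
Thus $g=\sum g_kG_k$ is continuous, and $\widetilde g=F$ by \eqref{eq:Gk}. By
\eqref{eq:F}, $g_0-1=F(0)-1$ is negligible, and the bound on $\pm J$ holds if
$\eps$ and $\delta$ are small.

\medskip\noindent{\it Step 4: proof of {\rm(a)}.} Let $\nu=\la+k$ and
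$H_\nu(z)=\frac12(H(z)+(-1)^\nu H(-z))$. For $y_*>0$ and a path $\Gamma_*$ from
$-iy_*$ to $iy_*$ in the right half-plane,
\begin{equation}\label{eq:coef}
\frac{g_k}{2\nu}=\frac1{\pi i}\int_{\Gamma_*}H_\nu(z)K_\nu(\la z)\frac{dz}z
+(-1)^\nu\int_0^{iy_*}H_\nu(z)I_\nu(\la z)\frac{dz}z .
\end{equation}
It suffices to check this for $H_\nu(z)=I_\mu(\la z)$ with $\mu-\nu$ even. We
use $K_\nu(e^{\pi i}\zeta)=(-1)^\nu K_\nu(\zeta)-\pi iI_\nu(\zeta)$. If
$\mu\ne\nu$, the two terms cancel by Lommel's formula
$$
\int I_\mu Z\,\frac{d\zeta}\zeta=\frac{\zeta(I_\mu'Z-I_\mu Z')}{\mu^2-\nu^2},
\qquad Z=I_\nu,K_\nu .
$$
If $\mu=\nu$, their sum is independent of $y_*$ and tends to $1/(2\nu)$ as
$y_*\to0$.

Choose $v_0\in(1,2)$ such that, for $v\le v_0$, the infimum defining $B(v)$ can
be restricted to $x\le\vr_0$. For $v\ge v_0$ put
$B_1(v)=\inf_{x>0}(u_1(x)-\phi_v(x))\le2R-\eps$. Since $h<0$ on $(0,\infty]$,
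the continuous function $B-B_1$ is positive, and it is at least $\eps$ for
large $v$. We take $2\delta<\inf_{v\ge v_0}(B-B_1)$. Then \eqref{eq:flat}
disposes of the terms with large $k/\la$. By compactness it remains to show
that $g_ke^{-\la B(v)}$ is negligible whenever $k\ge1$ and
$1+k/\la\to v<\infty$.

Suppose that $v\ge v_0$. We show that
$|g_k|\le e^{\la(B_1(v)+\delta)+o(n)}$. If $B_1(v)=2R-\eps$, this is
\eqref{eq:flat}. Otherwise consider the harmonic function
$\Psi=u_1-\phi_v=\omega-\psi_v$. It attains its minimum $B_1(v)$ over the
positive axis at a point $x_*$, and it exceeds $B_1(v)$ near $0$ and near
$\infty$. Some analytic arc on which $\Psi<B_1(v)$ leads from $x_*$ into the
first quadrant. Consider the component of $\{\Psi<B_1(v)\}$ in the quadrant
which contains this arc. By the minimum principle it has a boundary point
$iy_*$ with $y_*>0$ and $\Psi(iy_*)<B_1(v)$. Joining $x_*$ to $iy_*$ and
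reflecting, we get a path $\Gamma_*$ on which $\Psi\le B_1(v)$. This bounds the
first integral in \eqref{eq:coef}, by \eqref{eq:Debye}. For the second we use
$|I_\nu|\le1$ and $\omega(iy)\le\omega(iy_*)\le\Psi(iy_*)$ for $0<y\le y_*$.
The factor $1/z$ is harmless because of the factor $z^\la$ in $H$.

Suppose that $v<v_0$. Choose $0<y_*\le\vr_0$ with
$u(y_*)-\phi_v(y_*)<B(v)+c_2/2$. Apply \eqref{eq:coef} to $g-1$, with
$\Gamma_*$ the half-circle of radius $y_*$. The function $U(iy)$ increases for
$y>0$. So \eqref{eq:p} and \eqref{eq:F} give, in the same way,
$|g_k|\le e^{\la(B(v)-c_2/2)+o(n)}$.

\medskip\noindent{\it Step 5: proof of {\rm(b)} and {\rm(c)}.} We have
$$
g(t)w(t)=\frac\la{2\pi i}\int F(z)e^{-\la zt}\,dz
$$
along any path running upwards through a vertical strip. Our paths avoid the
disc $|z|<\Lambda\vr$, so it suffices to bound $u_2(z)-tx$ on them. For
$|z|\ge\vr_0$ we bound $u_1(z)-tx$ instead, with a margin independent of
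$\delta$, and then take $\delta$ small.

Let $|t|\le s$. Use the imaginary axis, indented along the left half of the
circle $|z|=\Lambda\vr$. Off the segments $\pm iJ$ we have $u_2-tx\le-c$. This
follows from \eqref{eq:d} on the half-circle, from \eqref{eq:c} for
$\Lambda\vr\le|y|\le\vr_0$, and from $u_1(iy)\le\eps h(iy)$ beyond. So $gw-g_J$
is negligible.

Choose $x_1<1$ so small that $|(u_1)_x|\le t_0/4$ for $|x|\le x_1$,
$y\in\pm\overline J$ and all small $\eps$. If $|t|\ge t_0/2$, replace each
segment $\pm iJ$ by the other three sides of a rectangle of width $x_1$ on
which $tx\ge0$. On the horizontal sides $u_1-tx\le u_1(iy)<0$. On the vertical
side $u_1-tx\le C\eps-x_1t_0/4<0$. This proves (b).

Let $-1+\delta_0\le t\le-s$, and take $x_0\in[0,X]$ with $u'(x_0)=|t|$. Use the
line $x=-x_0$ with two changes. For $y\in\pm J$ make rectangular detours to
$x=-x_0-x_1$. If the line meets the disc $|z|<\Lambda\vr$, pass to the left
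along its boundary. At a point with $x=-x_0-\tau$, $0\le\tau\le x_1$,
\eqref{eq:ridge} gives
$$
u_1(z)-tx+u^*(t)\le\eps h(|x|)+\eps h(iy)+C\tau^2-c\,\tau\min(y^2,1).
$$
On the detours this is negative, if first $x_1$ and then $\eps$ are small. On
the rest of the line it is non-positive, and it is bounded away from $0$ for
$|z|\ge\vr_0$. For $|z|\le\vr_0$ the margin comes from \eqref{eq:c}. The
circular arc occurs only if $x_0<\Lambda\vr$. In that case
$u^*(t)=x_0u'(x_0)-u(x_0)=O(\vr^3)$, and \eqref{eq:d} applies. Thus
$u_2-tx\le-u^*(t)-c$ on the whole path, uniformly in $t$. This proves (c).
\end{proof}

We can now show that extremal codes must oscillate.

\begin{prop}\label{thm:osc} Let $\cC$ be extremal and
$0<t_0\le\min(r_0,s)/3$. Let $J_0$ be an open interval with
$\overline{J_0}\subset(0,a)$ and $T(iy)<t_0/8$ on $\overline{J_0}$. If the
weights $W$ satisfy $|\widehat A_W(0)|\ge e^{-o(n)}$, then
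$$
\sup_{|r|\le t_0,\ y\in\pm J_0}
\Bigl|\int M_r(t)e^{i\la yt}\,dA_W(t)\Bigr|\ge e^{-o(n)} .
$$
\end{prop}

\begin{proof} Otherwise the supremum is negligible along a subsequence, to
which we pass. Fix an open interval $J$ with $\overline J\subset J_0$. We first
replace $M_r$ by a cut-off divided by $w$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-2t_0,2t_0]$ and supported in
$[-3t_0,3t_0]$. For a large constant $m$ write
$$
b_r(t):=\frac{\chi(t)e^{-\la m(t-r)^2}}{M_r(t)w(t)}
=\int_\R\widehat b_r(\eta)e^{i\la\eta t}\,d\eta .
$$
The function $n^{-1}\log\bigl(M_r(t)(1-t^2)^{n/2}\bigr)$ is holomorphic,
independent of $n$, and has a double zero at $r$. So
$|b_r(t+i\tau)|\le n^{C}e^{-\la((t-r)^2-C\tau^2)}$, both for $\tau=0$ and for
$|t|<2t_0$ with $\tau$ small. Two integrations by parts give
$|\widehat b_r(\eta)|\le n^C/(1+\eta^2)$. Shifting the segment
$|t-r|\le t_0/2$ slightly off the real axis shows that
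$\widehat b_r(\eta)$ is negligible, uniformly for $|\eta|\ge\eta_0>0$. Hence
$\int_{|\eta|\ge\eta_0}|\widehat b_r|$ is negligible.

By our assumption and \eqref{eq:A3}, $\int b_rM_re^{i\la yt}dA_W$ is therefore
negligible, uniformly for $|r|\le t_0$ and $y\in\pm J$. Integrate over $r$, and
put
$$
\chi_0(t)=\chi(t)\sqrt{\la m/\pi}\int_{-t_0}^{t_0}e^{-\la m(t-r)^2}dr\in[0,1].
$$
There is then $\eps_0>0$ such that, for large $n$,
$$
\Bigl|\int\chi_0e^{i\la yt}\,\frac{dA_W}w\Bigr|\le e^{-2\eps_0n}
\quad(y\in\pm J),\qquad
1-\chi_0(t)\le e^{-2\eps_0n}\quad(|t|\le t_0/2).
$$

Take $g$ from Proposition~\ref{thm:test} for this $\eps_0$. By (a) and
\eqref{eq:A2}, the integral $\int g\,dA_W=\sum g_k\widehat A_W(k)$ differs
negligibly from $\widehat A_W(0)$. We show that the integral is itself
negligible, which is a contradiction.

By (a) and $B\le2R$, the ratio $\sup|g|/|\cC|$ is negligible. This settles the
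complement of $[-1+\delta_0,s]$. The interval $[-1+\delta_0,-s]$ is settled by
(c) and \eqref{eq:A1}. On $[-s,s]$, the function $gw-\chi_0g_J$ is uniformly
negligible, by (b) and the bound for $1-\chi_0$. So \eqref{eq:A1} leaves only
$\int\chi_0g_J\,dA_W/w$, whose modulus is at most $e^{-\eps_0n+o(n)}$.
\end{proof}

For the opposite estimate we use a form of the double large sieve \cite{BI}
adapted to Euclidean balls.

\begin{lemma}\label{thm:sieve} Let $L_1,L_2\ge1$. Let $\Pi,\Pi'$ be positive
measures of mass at most $1$ on $\R^n\times\R^n$, supported in
$\{|X_j|\le L_j\sqrt n,\ j=1,2\}$. Suppose that each gives mass at most $m$ to
every product of two balls of radii $\sqrt n/L_1$ and $\sqrt n/L_2$. Then, with
an absolute constant $C$,
$$
\Bigl|\iint e^{i(X_1\cdot X_1'+X_2\cdot X_2')}\,d\Pi\,d\Pi'\Bigr|
\le(CL_1L_2)^nm .
$$
\end{lemma}

\begin{proof} Let $Z,Z'$ be independent standard Gaussian vectors in $\R^n$,
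and let $d=(1+L^{-4})^{1/2}$. A Gaussian integration gives
$$
e^{iX\cdot X'}=d^ne^{(|X|^2+|X'|^2)/(2L^2)}\,
\E\,e^{i(dX+Z/L)\cdot(dX'+Z'/L)} .
$$
Use this in both factors, with $L=L_1$ and $L=L_2$. The integral becomes
$\iint e^{iX\cdot X'}\varphi(X)\varphi'(X')\,dX\,dX'$ over
$\R^{2n}\times\R^{2n}$. Here $\varphi$ comes from $\Pi$ by multiplying with a
function bounded by $C^n$, dilating, and convolving with a Gaussian, and
similarly for $\varphi'$. Thus $\|\varphi\|_1\le C^n$. The density of $Z/L$ is
at most $C^n$ times that of $2Z/L$ plus an independent uniform vector in the
ball of radius $\sqrt n/L$. So $\|\varphi\|_\infty\le(CL_1L_2)^nm$. The same
bounds hold for $\varphi'$, and Plancherel's theorem finishes the proof.
\end{proof}

\begin{prop}\label{thm:two} Let $\cC$ be extremal. There is $\eps_1>0$ with the
following property. Let $y_0\to a$, let $y_1$ stay in a compact subset of
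$(a-\eps_1,a)$, and let $|r|\le r_0/3$. Let $\alpha,\beta$ be functions on
$\cC$ bounded by $1$. Then
$$
Q=\E\,\alpha(\xi)\beta(\xi')M_r(\xi\cdot\xi')\,e^{-i\la y_1\xi\cdot\xi'}\,
e^{i\la y_0(\xi\cdot\eta'-\eta\cdot\eta'+\eta\cdot\xi')}
$$
is negligible, where $\xi,\xi',\eta,\eta'$ are independent and uniform in
$\cC$.
\end{prop}

\begin{proof} Rescale $\cC$ to the sphere of radius $\sqrt n$, and let $\mu$ be
its uniform measure. Put $\theta=\la y_0/n$ and $\eps=\la(y_0-y_1)/n$. The total
phase is
\begin{equation}\label{eq:phase}
\eps\,\xi\cdot\xi'-\theta\,(\xi-\eta)\cdot(\xi'-\eta'),
\end{equation}
a bilinear form in the pairs $(\xi,\eta)$ and $(\xi',\eta')$. Suppose that
$|Q|\ge e^{-o(n)}$ along a subsequence.

\medskip\noindent{\it Step 1: removing $M_r$.} Let $\mathcal N(m,\tau)$ be the
Gaussian law on $\R^n$ with mean $m$ and covariance $\tau I$. Fix $\sigma>0$
with $\sigma^{-2}=r_0/3$. Call probability measures $\pi$ {\it regular} if, for
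some $m$ and some $\tau\in[1/2,1]$, the density of
$\pi*\mathcal N(0,\sigma^2)$ relative to $\mathcal N(m,\tau+\sigma^2)$ has norm
$e^{o(n)}$ in $L^2$ of the latter law.

Let $\rho=\sqrt{|r|}$, and let $\mathcal M_\rho(\xi,\zeta)$ be the density of
$\mathcal N(\rho\xi,1-\rho^2)$ relative to $\mathcal N(0,1)$. Put
$$
m_\rho(\zeta)=\int\mathcal M_\rho(\xi,\zeta)\,d\mu(\xi),\qquad
\mu_\zeta=\mathcal M_\rho(\cdot,\zeta)\mu/m_\rho(\zeta).
$$
For $\zeta$ with law $\mathcal N(0,1)$, the semigroup property reads
$M_r(\xi\cdot\xi'/n)=\E_\zeta\mathcal M_\rho(\xi,\zeta)
\mathcal M_\rho(\xi',\pm\zeta)$, with the sign of $r$. Hence
$$
Q=\E_\zeta\,m_\rho(\zeta)m_\rho(\pm\zeta)Q_\zeta .
$$
Here $Q_\zeta$ is defined like $Q$, but without $M_r$, and with $\xi,\xi'$
distributed according to $\mu_\zeta,\mu_{\pm\zeta}$.

Nelson's hypercontractive inequality \cite{N} and \eqref{eq:A3} give
$$
\|m_\rho\|_4^2\le\|m_{\sqrt3\rho}\|_2^2=\int M_{3|r|}\,dA\le e^{o(n)} .
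$$
By the Cauchy--Schwarz inequality, the event
$m_\rho(\zeta)m_\rho(\pm\zeta)|Q_\zeta|\ge|Q|/2$ therefore has probability at
least $e^{-o(n)}$.

Let $S(\zeta)\ge1$ be the squared $L^2$-norm of the density of
$\mu_\zeta*\mathcal N(0,\sigma^2)$ relative to
$\mathcal N(\rho\zeta,1-\rho^2+\sigma^2)$. Consider the pair of observations
$(\rho\xi+\sqrt{1-\rho^2}Z,\ \xi+\sigma Z')$. The quantity
$\E_\zeta m_\rho^2S$ is the squared $L^2$-norm of its density when $\xi$ has
law $\mu$, relative to its law when $\xi$ is standard Gaussian. A linear change
of variables turns the pair into one observation
$\sqrt{r'}\xi+\sqrt{1-r'}Z$ and independent noise, where
$$
\frac{r'}{1-r'}=\frac{\rho^2}{1-\rho^2}+\sigma^{-2}.
$$
Since $r'\le r_0$, we get $\E_\zeta m_\rho^2S=\int M_{r'}\,dA\le e^{o(n)}$. The
case $\rho=0$ shows that $\mu$ is regular.

By Markov's inequality we can choose $\zeta$ in the above event such that
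$m_\rho^2S\le e^{o(n)}$ at both $\zeta$ and $-\zeta$. Then $m_\rho(\zeta)$ and
$m_\rho(\pm\zeta)$ are at most $e^{o(n)}$, and hence also at least
$e^{-o(n)}$. So $|Q_\zeta|\ge e^{-o(n)}$, and all four variables in $Q_\zeta$
have regular laws.

\medskip\noindent{\it Step 2: iterated sums.} Fix an integer $p$ with
$p\ge\eps^{-2}$ for all large $n$. For each of the four variables, take $2p$
independent copies, add $p$ of them and subtract the others. Call the results
$X,Y,X',Y'$, corresponding to $\xi,\eta,\xi',\eta'$. We apply H\"older's
inequality with exponent $2p$ on each side of the bilinear form
\eqref{eq:phase}. This removes $\alpha$ and $\beta$, and gives
\begin{equation}\label{eq:Holder}
|Q_\zeta|^{4p^2}\le
\E\exp i\bigl(\eps X\cdot X'-\theta(X-Y)\cdot(X'-Y')\bigr).
\end{equation}

For sequences of probability measures write $\pi\preceq\pi'$ if the following
holds: whenever $0\le\varphi\le1$ and $\int\varphi\,d\pi'$ is negligible, so is
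$\int\varphi\,d\pi$. This relation is transitive, and it is preserved by
convolution and reflection. By the Cauchy--Schwarz inequality, regular measures
satisfy
$\pi*\mathcal N(0,\sigma^2)\preceq\mathcal N(m,\tau)*\mathcal N(0,\sigma^2)$.
We may thus replace the summands of $X$ by Gaussian ones, one at a time, using
the same noise $\sigma Z$ each time:
\begin{equation}\label{eq:dom}
\text{law}(X+\sigma Z)\preceq\mathcal N(0,2p\tau+\sigma^2).
\end{equation}

From now on the constants $C,C_1$ depend only on $\sigma$ and $a$. By
\eqref{eq:dom}, $|X|\le C\sqrt{pn}$ outside an event of negligible probability.
Let $\mathcal H$ be the set of centres of balls of radius $4\sqrt n$ which
contain $X$ with probability greater than $(C_1/\sqrt p)^n$. Within distance
$2\sigma\sqrt n$ of $\mathcal H$, the density of $X+\sigma Z$ exceeds
$(2/\sqrt p)^n$, if $C_1$ is large. The Gaussian density in \eqref{eq:dom} is
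at most $p^{-n/2}$. So this neighbourhood of $\mathcal H$ has Gaussian measure
at most $2^{-n}$. By \eqref{eq:dom}, the probability that $X\in\mathcal H$ is
negligible.

The same applies to $Y,X',Y'$. After discarding negligible mass from each of
the four laws, each is supported in the ball of radius $C\sqrt{pn}$ and gives
mass at most $(C_1/\sqrt p)^n$ to every ball of radius $2\sqrt n$.

\medskip\noindent{\it Step 3: the large sieve.} Apply Lemma~\ref{thm:sieve} to
the truncated laws of
$$
\bigl(\sqrt\theta\,(Y-X),\sqrt\eps\,X\bigr),\qquad
\bigl(\sqrt\theta\,(X'-Y'),\sqrt\eps\,X'\bigr),
$$
with $L_1=C\sqrt p$ and $L_2=C\sqrt{\eps p}$. Since $\eps\sqrt p\ge1$, a
product of balls as in the lemma confines $X$ and $X-Y$ to balls of radius
$\sqrt n$. It therefore confines $Y$ to a ball of radius $2\sqrt n$. By
independence we can take $m=(C_1^2/p)^n$. Up to a negligible error, the
right-hand side of \eqref{eq:Holder} is at most
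$$
(CL_1L_2)^nm\le(C\sqrt\eps)^n .
$$
The last constant does not depend on $p$ or $\eps$. So if $\eps_1$ is small,
this bound is negligible, contradicting $|Q_\zeta|\ge e^{-o(n)}$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:main1}:}

If the theorem fails, there is an extremal sequence $\cC$. Since $T(iy)\to0$ as
$y\uparrow a$, Proposition~\ref{thm:osc} applies to every sufficiently small
$t_0$ and every interval $J_0$ close enough to $a$. Take $W=1$. A diagonal
argument gives $r\to0$ and $y_0\to a$ with
$$
\Bigl|\int M_re^{i\la y_0t}\,dA\Bigr|\ge e^{-o(n)} .
$$
Let $\mathcal U$ be the operator with kernel $e^{i\la y_0\xi\cdot\eta}$ on
$L^2(\cC)$, for the uniform probability measure. The kernel $M_r(\xi\cdot\eta)$
is a scalar product of two vectors, depending on $\xi$ and on $\eta$, with
squared norms $M_{|r|}(1)=e^{o(n)}$. Hence $\|\mathcal U\|\ge e^{-o(n)}$.

The kernel of $\mathcal U\mathcal U^*\mathcal U$ is
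$$
W_0(\xi,\xi')=\E_{\eta,\eta'}\,
e^{i\la y_0(\xi\cdot\eta'-\eta\cdot\eta'+\eta\cdot\xi')} .
$$
Both $\overline{W_0}$ and $W=|W_0|^2$ are weights. The number
$\widehat A_W(0)$ is the squared Hilbert--Schmidt norm of
$\mathcal U\mathcal U^*\mathcal U$. So
$\widehat A_W(0)\ge\|\mathcal U\|^6\ge e^{-o(n)}$.

Apply Proposition~\ref{thm:osc} again, to this $W$, with
$t_0=\min(r_0,s)/3$ and a fixed interval $J_0$ whose closure lies in
$(a-\eps_1,a)$. Since $W$ is real, the sign of the frequency is immaterial. We
obtain $|r|\le t_0$ and $y_1\in J_0$ with
$$
\Bigl|\E\,\overline{W_0(\xi,\xi')}\,M_r(\xi\cdot\xi')\,
e^{-i\la y_1\xi\cdot\xi'}\,W_0(\xi,\xi')\Bigr|\ge e^{-o(n)} .
$$
But $\overline{W_0}$ is a convex combination of kernels
$\alpha(\xi)\beta(\xi')$ with $|\alpha|,|\beta|\le1$. So the left-hand side is
negligible by Proposition~\ref{thm:two}. This contradiction proves the theorem.
\hfill$\square$

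\section{Proof in the case of complex spheres}

We identify $\Omega_{2q}$ with $\Sp^{n-1}$, where $n=2q$. The real scalar
product is then $\Re(\xi\cdot\eta)$.

\medskip\noindent{\bf Proof of Theorem~\ref{thm:main2}:}

Clearly $N_\C(q,s)\le N(2q,s)$, so by Theorem~\ref{thm:main1} the rate of
$N_\C$ is less than $2R(s)$. If $f$ is admissible on $\Sp^{2q-1}$, then
$f(\Re\zeta)$ competes in the definition of $D_\C$. Hence
$D_\C(q,s)\le D(2q,s)$, and it remains to bound $D_\C$ from below.

Suppose that its lower rate is less than $2R(s)$. By continuity of $R$ there
are $s'<s$ and, for infinitely many $q$, competitors $f$ with
$f(1)\le e^{nR(s')}$. Averaging $f$ over the rotations of the disc keeps
exactly the terms with $j=k$ in its expansion. So we may assume that $f$ is
radial. Put
$$
\varphi(\zeta)=\frac{q-1}\pi f(\zeta)(1-|\zeta|^2)^{q-2},\qquad
L=\int|\varphi|,\qquad F(z)=\int e^{\la z\Re\zeta}\varphi(\zeta),
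$$
the integrals being over the unit disc with respect to area. Then
$\int\varphi=1$, and $\varphi\le0$ for $|\zeta|\le s$. Therefore
$\int_{|\zeta|>s}|\varphi|\ge L/2$.

The average of the kernel $f(\xi\cdot\eta)$ over $O(n)$ is given by a function
$f^\circ\in\mathcal P(\Sp^{n-1})$. It satisfies $f^\circ(1)=f(1)$,
$\int|f^\circ|w\le L$ and $\widetilde{f^\circ}=F$. The proof of \eqref{eq:PL}
used no sign condition on the values of the function. So
$|F|\le Le^{\la u+o(n)}$, where $u$ is now the function belonging to $s'$.

Since $\varphi$ is radial, its two-dimensional Laplace transform at
$\la(z_1,z_2)$ is $F\bigl(\sqrt{z_1^2+z_2^2}\bigr)$. For $z_1=x+iy_1$ and
$z_2=iy_2$ with $x>0$ we have
$$
\bigl|\Re\sqrt{z_1^2+z_2^2}\bigr|\le x,\qquad
|z_1^2+z_2^2|\ge y_1^2+y_2^2-x^2 .
$$
Fourier inversion in the plane and Lemma~\ref{thm:u} thus give
$$
|\varphi(\zeta)|\le Le^{\la(u(x)-x|\zeta|)+o(n)} .
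$$
For small $x$ we have $u(x)<sx$. Then $L^{-1}\int_{|\zeta|>s}|\varphi|$ is
negligible, a contradiction.
\hfill$\square$

\begin{rem}{\rm
The proof of Theorem~\ref{thm:main1} is by contradiction and uses compactness.
It gives no numerical value for $c(s)$, and no bound which is uniform as
$s\to0$ or $s\to1$. An explicit exponent for the kissing number below $R(1/2)$
would require quantitative versions of Propositions~\ref{thm:osc} and
\ref{thm:two}, which we have not worked out. The classical lower exponent
$-\frac12\log(1-s^2)$ remains well below $R(s)$.}
\end{rem}

\begin{thebibliography}{99}
\bibitem{BPP} C. Berg, A. P. Peron and E. Porcu, Schoenberg's theorem for real
and complex Hilbert spheres revisited, arXiv:1701.07214.
\bibitem{BI} E. Bombieri and H. Iwaniec, On the order of $\zeta(\frac12+it)$,
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 13 (1986), 449--472.
\bibitem{B} J. Bourgain, More on the sum-product phenomenon in prime fields and
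its applications, Int. J. Number Theory 1 (2005), 1--32.
\bibitem{DGS} P. Delsarte, J.-M. Goethals and J. J. Seidel, Spherical codes and
designs, Geom. Dedicata 6 (1977), 363--388.
\bibitem{H} L. H\"ormander, An Introduction to Complex Analysis in Several
Variables, 3rd ed., North-Holland, 1990.
\bibitem{KL} G. A. Kabatiansky and V. I. Levenshtein, Bounds for packings on a
sphere and in space, Problems Inform. Transmission 14 (1978), 1--17.
\bibitem{MP} V. A. Menegatto and A. P. Peron, Positive definite kernels on
complex spheres, J. Math. Anal. Appl. 254 (2001), 219--232.
\bibitem{N} E. Nelson, The free Markoff field, J. Funct. Anal. 12 (1973),
211--227.
\bibitem{DLMF} NIST Digital Library of Mathematical Functions, Chapter 10.
\bibitem{O} OpenAI, Ten Advances in Mathematics and Theoretical Computer
Science, 2026.
\bibitem{Sa} A. Salmon, The rate of the Delsarte bound for binary codes and
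spheres, arXiv:2610.21263.
\bibitem{S} I. J. Schoenberg, Positive definite functions on spheres, Duke
Math. J. 9 (1942), 96--108.
\end{thebibliography}

\end{document}
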